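\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=1.3in, bottom=1.3in, left=1in, right=1in]{geometry}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On computability of Julia sets of polynomial maps with integer coefficients.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a polynomial endomorphism of $\C^2$ with integer coefficients whose Julia set and filled Julia set are both non-computable.
\end{abstract}

\section{Introduction.}

The usual way to draw the filled Julia set $K_F$ of a polynomial map $F$ is to iterate the center of each pixel and to paint the pixel white once the orbit becomes large. What remains black is taken for $K_F$, and its boundary for the Julia set. The weak point is that an orbit which has lingered for a billion steps may leave at the next one. Can a cleverer program, which knows $F$ exactly, produce a picture of guaranteed accuracy?

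In one variable a great deal is known. Braverman and Yampolsky found quadratic polynomials with non-computable Julia sets \cite{BY06}, and later showed that the coefficient can be a computable number \cite{BY08}. Answering a question of Milnor, they also proved that the \emph{filled} Julia set of a polynomial in one variable is always computable \cite{BY08}. Computable Julia sets can take arbitrarily long to draw, both in the Siegel case \cite{BBY} and, as Dudko and Yampolsky showed \cite{DY}, in the Cremer case. There is also a one-parameter family of cubic polynomials with a non-computable bifurcation locus \cite{CRY}. In two variables, Boyd and Wolf \cite{BW} proved computability results for Axiom A skew products.

In each of these negative results, a coefficient is the limit of an infinite sequence of perturbations designed to defeat one program after another. The difficulty is thus stored in the digits of that coefficient, and nothing is learned about maps that can be written down in full. This leaves two questions:
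\begin{itemize}
\item[(I)] Can a polynomial map with integer coefficients have a non-computable Julia set?
\item[(II)] Are filled Julia sets still always computable in several variables?
\end{itemize}
As far as we know, (I) has been open in every dimension, and (II) has been open even for maps with arbitrary computable coefficients. Products of one-dimensional examples help with neither. We answer both questions with one map:

\medskip
\noindent
{\sl There is a polynomial endomorphism of $\C^2$ with integer coefficients for which drawing either the Julia set or the filled Julia set would solve the Halting Problem.}

\medskip
\noindent
For filled Julia sets the dimension is the least possible. Question (I) for polynomials in one variable remains open.

Our construction bears a resemblance to the argument of \cite{DY}. There, orbits take a very long time to cross a narrow gate near a parabolic point. Where they emerge is determined by a \emph{phase}, the fractional part of the crossing time. Different phases give visibly different Julia sets, so an adversary who sees a program's output can still select a phase which makes it wrong. With integer coefficients there is no parameter left for the adversary to adjust; in our map the dynamics selects the phases: the phase of each crossing determines the length of the next one. The crossing time of a parabolic gate involves $\pi$, which does not suit integer coefficients. Our gate is a saddle, whose crossing time and phase obey exact arithmetic rules.

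Several ingredients are borrowed. Successive parabolic crossings, each timing the next, produce the wandering domains of \cite{ABDPR,AB}. Passages near saddles produce those of \cite{BB}, and cycles of saddles with growing passage times go back to Bowen (see \cite{Tak}). The use of Runge's theorem to prescribe dynamics follows \cite{EL}. The arithmetic coding of computations is due to Minsky and Conway \cite{Min,Con}. Computations have been simulated before by piecewise linear maps \cite{KCG}, by transcendental analytic maps \cite{KM}, and by real polynomial vector fields in higher dimensions \cite{GCB,CMP}. A statement about Julia sets needs more: the simulation must be polynomial, must stay bounded, and must run correctly forever on an open set of \emph{complex} initial points.

We recall the Julia sets of a map of $\C^2$ in \S~\ref{sec:julia} and the necessary notions of computability in \S~\ref{sec:comput}. The main theorem is stated in \S~\ref{sec:result}. The gates are built in \S~\ref{sec:gates}, and the proof is completed in \S~\ref{sec:proof}.

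\subsection{Julia sets in two variables}
\label{sec:julia}

We use the norm $\|(x,y)\|=\max(|x|,|y|)$ on $\C^2$, so that balls are bidisks. A polynomial map $F=(f,g)$ of degree $d\geq2$ is \emph{regular} if the homogeneous parts of degree $d$ of $f$ and $g$ have no common zero other than the origin. Such a map extends to a holomorphic endomorphism of $\mathbb P^2$, and it is open. Its \emph{filled Julia set} $K_F$ is the compact set of points with bounded orbits. Its \emph{Fatou set} is the largest open set on which the iterates form a normal family. By Montel's theorem, the Fatou set contains the interior of $K_F$.

Several different sets are called the Julia set in two variables. The smallest is the support $J^*_F$ of the equilibrium measure of $F$. We need only the following standard facts about it (see \cite{BJ}):
\begin{equation}\label{EqSmall}
J^*_F\text{ is closed and non-empty},\qquad J^*_F\subset\partial K_F,\qquad F^{-1}(J^*_F)=J^*_F.
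\end{equation}
To treat all the definitions at once, we call a closed set $J\subset\C^2$ \emph{a Julia set of $F$} if it contains $J^*_F$ and does not meet the interior of $K_F$. This includes $J^*_F$, the boundary $\partial K_F$, and the complement of the Fatou set in $\C^2$.

\subsection{Preliminaries on computability}
\label{sec:comput}

We use the standard notion of computability for sets, as in \cite{BY06,BY08}. Our map has integer coefficients, so no oracle is needed.

\begin{Def}\label{DefComp}
A closed set $S\subset\C^2$ is computable if there is a Turing Machine which, given a point $z\in(\Q+i\Q)^2$ and a rational $r>0$, halts with the output $1$ if $\dist(z,S)\leq r$, with the output $0$ if $\dist(z,S)\geq 2r$, and with either output otherwise.
\end{Def}

A real number is computable if a Turing Machine can approximate it with any prescribed accuracy. Let $H\subset\N$ be the set of indices of the Turing Machines which halt on the empty input. The set $H$ can be enumerated by an algorithm, and its complement cannot.

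It is convenient to replace machines by arithmetic. Fix an integer $p\geq2$. Every integer $n\geq1$ can be written uniquely as
$$n=pm-k,\qquad m\geq1,\quad 0\leq k<p,$$
and we call $k$ the \emph{phase} of $n$. A \emph{Conway rule} declares each phase to be \emph{working}, \emph{final of type $1$}, or \emph{final of type $2$}, and assigns integers $\alpha_k\geq1$ and $\beta_k$ to each working phase $k$. It defines the partial function
$$\varphi(pm-k)=\alpha_km+\beta_k\qquad(k\text{ working}).$$
The following is a form of the theorem of Minsky and Conway \cite{Min,Con}.

\begin{Lm}\label{LmConway}
There are a Conway rule and computable sequences $n_e^1,n_e^2$ with the following properties, for $i=1,2$. The $\varphi$-orbit of $n_e^i$ consists of positive integers. If $e\notin H$, it continues forever. If $e\in H$, it ends at a number whose phase is final of type $i$.
\end{Lm}

\begin{proof}
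A register machine has finitely many states and finitely many registers holding non-negative integers. In each non-final state it either adds $1$ to a given register, or tests a given register and subtracts $1$ if it is positive. It then moves to a new state, which may depend on the result of the test. By \cite{Min}, some such machine, started with $e$ in the first register and $0$ in the others, reaches its final state exactly when $e\in H$.

Take two copies of this machine with disjoint sets of states, and number all the states $0,\dots,N-1$. Attach distinct primes $\pi_j$ to the registers, and put $p=N\prod\pi_j$. Encode the configuration with state $s$ and register contents $r_j$ by
$$n=Nw+s,\qquad w=\prod\pi_j^{r_j}.$$
The phase $k$ of $n$ determines $s$ and the residue of $w$ modulo $\prod\pi_j$. Hence it determines which registers are empty. Declare $k$ final of type $i$ if $s$ is the final state of the $i$-th copy. Otherwise the next configuration has the code $N\gamma w+s'$, where the state $s'$ and the factor $\gamma\in\{1,\pi_j,1/\pi_j\}$ depend only on $k$, and $\gamma w$ is an integer. Since $Nw=pm-k-s$, this code equals $\alpha_km+\beta_k$, with the integers $\alpha_k=\gamma p$ and $\beta_k=s'-\gamma(k+s)$. Let $n_e^i$ be the code of the initial configuration of the $i$-th copy with input $e$.
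\end{proof}

\subsection{The main result}
\label{sec:result}

\begin{Th}\label{ThMain}
There is a regular polynomial endomorphism $F$ of $\C^2$ with integer coefficients such that $K_F$ is not computable and no Julia set of $F$ is computable.

More precisely, there are computable sequences of points $z_e^1,z_e^2\in\Q^2$ and of rational numbers $r_e>0$ such that the open balls $B_e^i\subset\C^2$ with centers $z_e^i$ and radius $r_e$ have the following properties:
\begin{itemize}
\item[$1)$] if $e\notin H$, then $B_e^1\cup B_e^2\subset K_F$;
\item[$2)$] if $e\in H$, then $B_e^1\cap K_F=\varnothing$ and $z_e^2\in J_F^*$.
\end{itemize}
\end{Th}

\noindent
In words, the $e$-th Turing Machine is assigned two pixels. If it halts, then the first disappears from the filled Julia set, and a piece of the Julia set appears in the second. The degree of $F$ is large, and we make no attempt to reduce it.

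\begin{Co}\label{CoMain}
The map $F$ of Theorem~\ref{ThMain} can be chosen so that, in addition:
\begin{itemize}
\item[$a)$] no algorithm decides whether a given point of $\Q^2$ has a bounded orbit;
\item[$b)$] the four-dimensional volume of $K_F$ is a non-computable number;
\item[$c)$] $F$ has a wandering Fatou component.
\end{itemize}
\end{Co}

\noindent
The first polynomial maps with wandering components were found in \cite{ABDPR}, and have $\pi^2/4$ among their coefficients. We do not know of an earlier example defined over $\Z$.

\section{Saddle gates}
\label{sec:gates}

The mechanism is already visible for the linear saddle $T(u,v)=(2^pu,v/2)$. If $n=pm-k$, then
$$T^m(2^{-n}\xi,\,v)=(2^k\xi,\,2^{-m}v).$$
As $n\to\infty$ with $k$ fixed, these high iterates converge, in the coordinates $(\xi,v)$, to the transit map $(\xi,v)\mapsto(2^k\xi,0)$. This map plays the role that the Lavaurs map plays in \cite{DY}: the phase $k$ of a long crossing becomes a macroscopic position at the exit. In addition, the second coordinate remembers the crossing time $m$. We shall join such saddles along invariant lines, so that one trip through four of them replaces $n$ by $\varphi(n)$.

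Fix the Conway rule of Lemma~\ref{LmConway}. Put $L=2^{p+1}$, and fix an integer $\rho\geq\max\{1000,(p+2)L\}$. We call the numbers $\rho+jL$, $1\leq j\leq p+1$, \emph{marked}. Let $\mathcal D$ be the collection of the closed disks
$$\Delta=\{|t|\leq\rho\},\qquad C(c)=\{|t-c|\leq 3/4\},\qquad E_k(c)=\{|t-c-2^k|\leq1/8\},$$
where $c$ is marked and $0\leq k<p$. These disks are pairwise disjoint and lie in $\{|t|\leq2\rho\}$. Denote the marked numbers by $a_0,\dots,a_{p-1},a$ when they serve as values of $x$. Choose two distinct marked numbers $b,b'$ to serve as values of $y$. Finally, put $q_1=(9\rho,0)$ and $q_2=(0,0)$.

We define a model map $\Phi$ on the union of the bidisks $D\times D'$, where $D,D'\in\mathcal D$. When $x\in C(c)$ we write $u=x-c$, and when $y\in C(c')$ we write $v=y-c'$. In the table below, the rows (G) are gates and the rows (T) are transfers between them.
$$
\begin{array}{llll}
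 &\text{bidisk}&\Phi(x,y)&\\[2pt]
\text{(G1)}& C(a)\times C(b) & (a+2^pu,\ b+v/2)&\\
\text{(T1)}& E_k(a)\times C(b) & (a_k+1/2,\ b+2v)&\text{all }k\\
\text{(G2)}& C(a_k)\times C(b) & (a_k+2^{-\alpha_k}u,\ b+2v)&k\text{ working}\\
\text{(T2)}& C(a_k)\times E_0(b) & (a_k+2^{1-\beta_k}u,\ b'+1/2)&k\text{ working}\\
\text{(G3)}& C(a_k)\times C(b') & (a_k+2u,\ b'+v/2)&k\text{ working}\\
\text{(T3)}& E_0(a_k)\times C(b') & (a+1/2,\ b'+2v)&k\text{ working}\\
\text{(G4)}& C(a)\times C(b') & (a+u/2,\ b'+2v)&\\
\text{(T4)}& C(a)\times E_0(b') & (a+2u,\ b+1/2)&\\
\text{(G5)}& C(a_k)\times C(b) & (a_k,\ b+2v)&k\text{ final}\\
\text{(T5)}& C(a_k)\times E_0(b) & q_i&k\text{ final of type }i
\end{array}
$$
On every remaining bidisk, $\Phi$ acts on the two coordinates separately: by $t\mapsto t^2-2$ on a coordinate lying in $\Delta$, and by the identity on any other coordinate. Thus on each $D\times D'$ the model is a polynomial map $\Phi_{D,D'}$ with rational coefficients. We call the lines
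$$x=a,\qquad x=a_k\ \ (k\text{ working}),\qquad y=b,\qquad y=b'$$
\emph{tracks}. Inspection of the table shows that whenever $D\times D'$ meets a track, $\Phi_{D,D'}$ maps that track into itself. This is what allows the tracks to be kept exactly invariant when we pass to a single polynomial.

\begin{Prop}\label{PropApprox}
For every $\eta>0$ there is a regular polynomial endomorphism $F=(f,g)$ with rational coefficients such that:
\begin{itemize}
\item[$1)$] $\|F-\Phi\|\leq\eta$ on every bidisk $D\times D'$, where $D,D'\in\mathcal D$;
\item[$2)$] $F$ maps each track into itself, and has the same value and derivative as $\Phi$ at each point $(c,c')$ with $c,c'$ marked;
\item[$3)$] $f-(x^2-2)$ is divisible by $x^2(x^2-4)^2$, and $g-(y^2-2)$ is divisible by $y^2(y^2-4)^2$;
\item[$4)$] $\|F(z)\|\geq2\|z\|$ whenever $\|z\|\geq8\rho$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $S$ consist of $0$, $\pm2$ and the marked numbers, and put $W(t)=\prod_{c\in S}(t-c)^2$. Let $X$ be the union of the disks of $\mathcal D$. For $D\in\mathcal D$, let $\mathbf 1_D$ be the locally constant function near $X$ which equals $1$ on $D$ and $0$ on the other disks.

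Choose $h_D\in\Q[t]$ with the same value and derivative as $\mathbf 1_D$ at each point of $S$. Then $(\mathbf 1_D-h_D)/W$ is holomorphic near $X$ and commutes with complex conjugation. The complement of $X$ is connected. By Runge's theorem, this function can be approximated uniformly on $X$ by polynomials. By symmetrizing and rounding, we may take their coefficients to be rational. We obtain $\chi_D\in\Q[t]$, as close to $\mathbf 1_D$ on $X$ as we wish, with the same value and derivative as $\mathbf 1_D$ on $S$. Replacing one of these polynomials by $1$ minus the sum of the others, we also arrange that $\sum_D\chi_D=1$. Put
$$F_0(x,y)=(f_0,g_0)=\sum_{D,D'\in\mathcal D}\chi_D(x)\chi_{D'}(y)\,\Phi_{D,D'}(x,y).$$

If the approximations are good enough, then $\|F_0-\Phi\|\leq\eta/2$ on $X\times X$. Now let $c\in S$ lie in the disk $D$. Modulo $(x-c)^2$ we have
$$F_0(x,y)\equiv\sum_{D'}\chi_{D'}(y)\,\Phi_{D,D'}(x,y).$$
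If $x=c$ is a track, then the first coordinate of every $\Phi_{D,D'}(c,y)$ equals $c$, and so $f_0(c,y)=c$. If $c\in\{0,\pm2\}$, then the first coordinate of every $\Phi_{D,D'}$ is $x^2-2$, and so $f_0\equiv x^2-2$ modulo $(x-c)^2$. The same arguments apply to $g_0$. At a point $(c,c')\in D\times D'$ with $c,c'\in S$, the product $\chi_D(x)\chi_{D'}(y)$ equals $1$ up to terms of second order, and all the other products vanish to second order. Hence $F_0$ satisfies $2)$ and $3)$.

For a large integer $M$, set
$$F(x,y)=F_0(x,y)+\Bigl(W(x)\bigl(x/4\rho\bigr)^M,\ W(y)\bigl(y/4\rho\bigr)^M\Bigr).$$
The added term preserves $2)$ and $3)$. It tends to $0$ on $X\times X$ as $M\to\infty$, which gives $1)$. For large $M$ the top homogeneous part of $F$ is a multiple of $(x^d,y^d)$, so $F$ is regular.

To check $4)$, choose $A>0$ and $d_0\geq1$ with $\|F_0(z)\|\leq A\|z\|^{d_0}$ for $\|z\|\geq1$. Let $t=\|z\|\geq8\rho$, and say $|x|=t$. Then $|W(x)|\geq1$, and for $M\geq d_0$
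$$|f(z)|\geq\bigl(2^{M-d_0}(4\rho)^{-d_0}-A\bigr)\,t^{d_0}.$$
This is at least $2t$ once $M$ is large.
\end{proof}

From now on $F$ is a map given by Proposition~\ref{PropApprox}. The constants in $O(\cdot)$ depend only on the model $\Phi$. In particular, they do not depend on $\eta$, on $F$, or on the integer $n$ below.

We say that a coordinate has \emph{level $n$ over $c$ with error $\theta$} if it equals $c+2^{-n}e^\theta$. Put $\eps=2^{-p-5}$. If $|\theta|\leq2\eps$, then such a coordinate lies in $C(c)$ when $n\geq1$, and in $E_k(c)$ when $n=-k$ with $0\leq k<p$. For $n\geq1$, define the \emph{window}
$$\mathcal W(n)=\bigl\{\bigl(a+2^{-n}e^{\theta_1},\ b+2^{-1}e^{\theta_2}\bigr):\ |\theta_1|,|\theta_2|<\eps\bigr\}.$$
It contains the open ball of radius $\eps2^{-n-1}$ centered at the real point $(a+2^{-n},\,b+1/2)$.

\begin{Prop}\label{PropTransit}
If $\eta$ is small enough, then the following holds for every $n=pm-k\geq1$.
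\begin{itemize}
\item[$1)$] Let $k$ be working, and let $n'=\varphi(n)\geq1$. Then $F^{2m+2n'+4}$ maps $\mathcal W(n)$ into the part of $\mathcal W(n')$ where both errors are less than $\eps/10$ in modulus. The intermediate images lie in $\{\|z\|\leq2\rho\}$.
\item[$2)$] Let $k$ be final of type $i$. Then $F^{2m+2}$ maps $\mathcal W(n)$ into the closed ball of radius $\eta$ centered at $q_i$.
\end{itemize}
\end{Prop}

\begin{proof}
We first estimate a single step. Suppose that on the bidisk $C(c)\times D'$ the table prescribes $u\mapsto\mu u$ with $\mu\neq0$. Then $x=c$ is a track, so $h=(f-c)/u$ is a polynomial. By the maximum principle in $x$, we have $|h-\mu|\leq4\eta/3$ on the bidisk. Thus $F$ changes the level of $x$ as the model does, and changes its error by $O(\eta)$.

If moreover $D'=C(c')$, as happens in a gate, then $h(c,c')=\mu$ by Proposition~\ref{PropApprox}, part $2)$. The Schwarz lemma gives $|h-\mu|\leq2\eta\max(|u|,|v|)$. So in a gate the error changes only by
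\begin{equation}\label{EqGate}
O\bigl(\eta\,(|u|+|v|)\bigr).
\end{equation}
The same estimates hold for the second coordinate. Finally, when the table sends a coordinate to a constant $c+1/2$, the map $F$ sends it to level $1$ over $c$ with error $O(\eta)$, \emph{whatever its previous error was}.

Let $k$ be working. Write $[c,j\,;\,c',j']$ for a point whose coordinates have levels $j$ over $c$ and $j'$ over $c'$. As long as both errors are at most $2\eps$ in modulus, the levels determine the bidisk containing the point. The orbit of a point of $\mathcal W(n)$ then follows the itinerary
\begin{align*}
[a,n\,;\,b,1]&\xrightarrow{\ m\text{ times (G1)}\ }[a,-k\,;\,b,m+1]\xrightarrow{\text{(T1)}}[a_k,1\,;\,b,m]\\
&\xrightarrow{\ m\text{ times (G2)}\ }[a_k,\alpha_km+1\,;\,b,0]\xrightarrow{\text{(T2)}}[a_k,n'\,;\,b',1]\\
&\xrightarrow{\ n'\text{ times (G3)}\ }[a_k,0\,;\,b',n'+1]\xrightarrow{\text{(T3)}}[a,1\,;\,b',n']\\
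&\xrightarrow{\ n'\text{ times (G4)}\ }[a,n'+1\,;\,b',0]\xrightarrow{\text{(T4)}}[a,n'\,;\,b,1].
\end{align*}
During the crossing of a gate, one level rises by at least $1$ at each step and the other falls by at least $1$. Both are at least $1$ at every point to which the gate is applied. Therefore the sum of $|u|+|v|$ over the crossing, or over any initial part of it, is at most $2e^{2\eps}<3$. By \eqref{EqGate}, the crossing changes the errors by $O(\eta)$ in total, however long it lasts.

There are four crossings and four transfers. By induction on the number of steps, the errors never exceed $\eps+O(\eta)$. This is less than $2\eps$ for small $\eta$, so the itinerary is indeed followed to its end. The initial error of $x$ is erased by (T1), and that of $y$ by (T2). Hence both final errors are $O(\eta)$, which proves $1)$.

Now let $k$ be final. The first line of the itinerary is unchanged, and it brings the orbit to the bidisk of (G5). There $f-a_k$ is bounded by $\eta$ and vanishes at the center. By the Schwarz lemma, consecutive points of the orbit satisfy
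$$|u_{j+1}|\leq\tfrac12\max(|u_j|,|v_j|)$$
for small $\eta$. So $x$ stays in $C(a_k)$, and $\sum|u_j|\leq2|u_0|+\sum|v_j|$. The level of $y$ falls from $m$ by $1$ at each step, so $\sum|v_j|\leq e^{2\eps}$. By \eqref{EqGate}, the error of $y$ again changes by $O(\eta)$ in total. After $m$ steps the orbit lies in $C(a_k)\times E_0(b)$, and (T5) sends it to within $\eta$ of $q_i$.
\end{proof}

\section{Constructing non-computable Julia sets}
\label{sec:proof}

A computation which ends with type $1$ sends its whole window to the escaping region. One which ends with type $2$ sends it close to $q_2$, but we do not know exactly where, and the image may be extremely small. To be sure that it meets the Julia set, we use the fact that real orbits stay real, together with the following auxiliary statement.

\begin{Prop}\label{PropSquare}
If $\eta$ is small enough, then $J_F^*$ contains the real square $[-2,2]^2$.
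\end{Prop}

\begin{proof}
Put $P(\xi)=(2\cos\xi_1,2\cos\xi_2)$ and $h=\log(\rho/2)$. Let
$$\Sigma_t=\{\xi\in\C^2:\ |\im\xi_1|\leq t,\ |\im\xi_2|\leq t\}.$$
Then $P(\Sigma_h)\subset\Delta\times\Delta$. We begin by lifting $F$ through $P$.

By Proposition~\ref{PropApprox}, part $3)$, we can write $f=x^2-2+x^2(x^2-4)\kappa$, where $\kappa$ is a real polynomial. By part $1)$ and the maximum principle in $x$, we have $\kappa=O(\eta)$ on $\Delta\times\Delta$. Note that
$$f+2=x^2\bigl(1+(x^2-4)\kappa\bigr),\qquad 2-f=(4-x^2)\bigl(1+x^2\kappa\bigr).$$
For $(x,y)=P(\xi)$ with $\xi\in\Sigma_h$, define
$$c=\cos\xi_1\sqrt{1+(x^2-4)\kappa},\qquad s=\sin\xi_1\sqrt{1+x^2\kappa},$$
using the principal square roots. Then $4c^2=f+2$ and $4s^2=2-f$. Hence $c^2+s^2=1$ and
$$f=2(c^2-s^2)=(c+is)^2+(c+is)^{-2}.$$
The function $(c+is)e^{-i\xi_1}$ equals $1+O(\eta)$ on $\Sigma_h$ and has modulus $1$ on $\R^2$. Write it as $e^{i\omega_1/2}$, where $\omega_1=O(\eta)$ is holomorphic and is real on $\R^2$. Then $f\circ P=2\cos(2\xi_1+\omega_1)$. Treating $g$ in the same way, we obtain
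$$F\circ P=P\circ\widetilde F\ \text{ on }\Sigma_h,\qquad \widetilde F(\xi)=2\xi+\omega(\xi),\qquad \widetilde F(\R^2)\subset\R^2.$$
By the Cauchy estimates, for small $\eta$ the map $\omega$ is bounded by $1$ and is $\frac13$-Lipschitz on the convex set $\Sigma_{h-1}$.

For $\zeta\in\Sigma_{2h-3}$, the map $\xi\mapsto(\zeta-\omega(\xi))/2$ is a contraction of $\Sigma_{h-1}$ into itself. Its fixed point $G(\zeta)$ is the unique solution of $\widetilde F(\xi)=\zeta$ in $\Sigma_{h-1}$. The resulting map
$$G:\Sigma_{2h-3}\to\Sigma_{h-1}\subset\Sigma_{2h-3}$$
is $\frac35$-Lipschitz, and $G\circ\widetilde F$ is the identity on $\R^2$.

Pick any $w\in J_F^*$. By Proposition~\ref{PropApprox}, part $4)$, we have $\|w\|<8\rho$. If $w=P(\zeta)$, then $e^{|\im\zeta_j|}\leq9\rho\leq e^{2h-3}$ for $j=1,2$, since $\rho\geq1000$. So $\zeta\in\Sigma_{2h-3}$.

Let $\xi\in\R^2$. For each $n$ choose $\zeta^{(n)}\in\zeta+2\pi\Z^2$ whose distance from $\widetilde F^n(\xi)$ is bounded independently of $n$. Then
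$$\|G^n(\zeta^{(n)})-\xi\|\leq(3/5)^n\,\|\zeta^{(n)}-\widetilde F^n(\xi)\|\to0.$$
The point $P(G^n(\zeta^{(n)}))$ is mapped to $w$ by $F^n$, so it belongs to $J_F^*$ by \eqref{EqSmall}. Since $J_F^*$ is closed, it contains $P(\xi)$. It remains to note that $P(\R^2)=[-2,2]^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThMain}]
Fix $\eta<1$ so small that Propositions~\ref{PropTransit} and~\ref{PropSquare} apply. With $n_e^i$ as in Lemma~\ref{LmConway}, set
$$z_e^i=\bigl(a+2^{-n_e^i},\ b+1/2\bigr),\qquad r_e=\eps\,2^{-\max(n_e^1,n_e^2)-1}.$$
Then $B_e^i\subset\mathcal W(n_e^i)$. By Proposition~\ref{PropTransit}, the orbit of this window visits in turn the windows indexed by the $\varphi$-orbit of $n_e^i$.

If $e\notin H$, these visits go on forever, and the orbit never leaves $\{\|z\|\leq2\rho\}$. This proves $1)$.

If $e\in H$, then some iterate of $F$ maps $B_e^i$ to within $\eta$ of $q_i$. For $i=1$ the image lies in $\{\|z\|\geq8\rho\}$, so all of $B_e^1$ escapes. For $i=2$ the image of $z_e^2$ is a real point within $\eta$ of the origin. It belongs to $J_F^*$ by Proposition~\ref{PropSquare}, and hence so does $z_e^2$, by \eqref{EqSmall}. This proves $2)$.

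Suppose that a Turing Machine computes $K_F$. On the input $(z_e^1,r_e/2)$ it must output $1$ if $e\notin H$, and $0$ if $e\in H$. So it decides $H$, which is impossible. Suppose that a Turing Machine computes a Julia set $J$ of $F$. If $e\notin H$, then $B_e^2$ lies in the interior of $K_F$, and $\dist(z_e^2,J)\geq r_e$. If $e\in H$, then $z_e^2\in J$. So the output on $(z_e^2,r_e/2)$ again decides $H$.

It remains to clear denominators. By Proposition~\ref{PropApprox}, part $3)$, the point $z_*=(2,2)$ is fixed, and $DF(z_*)$ is multiplication by $4$. Let $\Lambda$ be a common denominator of the coefficients of $z\mapsto F(z_*+z)$. The conjugate map
$$z\mapsto\Lambda^{-1}\bigl(F(z_*+\Lambda z)-z_*\bigr)$$
has no constant term and has linear part $4z$. Its coefficients of degree $j\geq2$ are those of $F(z_*+z)$ multiplied by $\Lambda^{j-1}$, so they are integers. The conjugacy is a rational translation followed by a rational scaling, and it preserves all the assertions of the theorem.
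\end{proof}

\begin{proof}[Proof of Corollary~\ref{CoMain}]
All three properties are preserved by the last conjugacy, so we work with the map $F$ before that change of coordinates.

$a)$ The orbit of $z_e^1$ is bounded if and only if $e\notin H$.

$b)$ The set $K_F$ is the decreasing intersection of the sets
$$K_j=\{z:\ \|F^l(z)\|\leq8\rho\ \text{ for }0\leq l\leq j\}.$$
The sets $K_j\setminus B_e^1$ are bounded and semi-algebraic over $\Q$, so their volumes can be computed from $j$ and $e$ with any accuracy. Let $V=\vol K_F$. As $j\to\infty$, these volumes decrease to $V$ if $e\in H$, and to $V-\vol B_e^1$ if $e\notin H$. Thus $e\notin H$ if and only if $\vol(K_j\setminus B_e^1)<V$ for some $j$. If $V$ were computable, this would enumerate the complement of $H$.

$c)$ There is an $e\notin H$ for which the $\varphi$-orbit $n_0,n_1,\dots$ of $n_e^1$ has no repetitions. Otherwise we could enumerate the complement of $H$ by waiting for a repetition. For this $e$ we have $n_j\to\infty$. Let $\tau_j$ be the time at which $\mathcal W(n_0)$ arrives in $\mathcal W(n_j)$.

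In the coordinates $(\theta_1,\theta_2)$, the passage from one window to the next is a holomorphic map from the ball of radius $\eps$ into the ball of radius $\eps/10$. By the Cauchy estimates, it is $\frac19$-Lipschitz on the smaller ball. Hence the diameter of $F^{\tau_j}(\mathcal W(n_0))$ tends to zero. Along a subsequence, $F^{\tau_j}$ converges on $\mathcal W(n_0)$ to a constant $q=(a,y_0)$ with $y_0\in C(b)\setminus\{b\}$. The point $q$ is not periodic. Indeed, on the track $x=a$ the gate (G1) multiplies $v$ by $\frac12+O(\eta)$, so the orbit of $q$ converges to $(a,b)\neq q$.

The window $\mathcal W(n_0)$ lies in the interior of $K_F$, and hence in a Fatou component $\Omega$. Suppose that $F^i(\Omega)$ and $F^{i+l}(\Omega)$ lie in the same Fatou component $\Omega'$ for some $i\geq0$ and $l\geq1$. Along our subsequence, the maps $F^{\tau_j-i}$ converge to $q$ on the open set $F^i(\mathcal W(n_0))$. By normality and the identity theorem, they converge to $q$ on all of $\Omega'$. For $z\in\mathcal W(n_0)$ we get
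$$q=\lim F^{\tau_j-i}\bigl(F^{i+l}(z)\bigr)=\lim F^l\bigl(F^{\tau_j}(z)\bigr)=F^l(q),$$
a contradiction. Therefore $\Omega$ is wandering.
\end{proof}

\end{document}
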